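\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bk}{\Bbbk}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Spec}{\operatorname{Spec}}
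\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\lct}{\mathrm{lct}}
\newcommand{\Arn}{\mathrm{Arn}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\mldk}{\mathrm{mld}^{\mathrm{K}}}

\numberwithin{equation}{section}

\title[Boundedness of log Fano cones]{An elementary proof of the boundedness of K-semistable log Fano cone singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Zhuang's criterion for the boundedness of K-semistable log Fano cone singularities in terms of local volumes and minimal log discrepancies of Koll\'ar components. The hypothesis on Koll\'ar components is never used, so we also recover the stronger boundedness theorem of Xu and Zhuang. The argument works with the Hilbert function of the coordinate ring. It needs neither the minimal model program, nor complements, nor any boundedness theorem for Fano varieties.
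\end{abstract}

\maketitle

\section{Introduction}

By the stable degeneration theorem \cite{XZ25}, K-semistable log Fano cones serve as models for all klt singularities. It is therefore important to know when a set of such cones is bounded. Zhuang \cite[Theorem 1.2]{Zhu24b} answered this question using two invariants, the local volume $\hvol$ and the minimal log discrepancy of Koll\'ar components $\mldk$.

\begin{thm}[=Corollary \ref{cor:main}] \label{main:criterion}
Let $n\in\bN$ and let $I\subseteq[0,1]$ be finite. For a set $\cS$ of $n$-dimensional K-semistable log Fano cone singularities with coefficients in $I$, the following are equivalent.
\begin{enumerate}
\item $\cS$ is bounded.
\item There are $\varepsilon,A>0$ such that every $x\in(X,\Delta)$ in $\cS$ satisfies
\[
\hvol(x,X,\Delta)\ge\varepsilon\quad\text{and}\quad\mldk(x,X,\Delta)\le A.
\]
\end{enumerate}
\end{thm}

The original proof goes through an effective birationality theorem for projective orbifold cones. It depends on the boundedness of log Fano pairs of bounded index \cite{HMX14}, the finite degree formula \cite{XZ21}, uniform rational polytopes \cite{HLS19} and the minimal model program \cite{BCHM10}. Xu and Zhuang \cite{XZ24} later showed that the bound on $\mldk$ can be dropped from (2). They use Birkar's complements \cite{Bir19}, log birational boundedness and a minimal model program on bounded models, and they appeal to \cite{Zhu24b} for the torus action. These are the only two proofs we know. (For Fano varieties in positive characteristic, Luo \cite{Luo26} has recently given a direct boundedness proof using the $F$-signature.)

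In this article we prove Theorem \ref{main:criterion}, in the stronger form of Xu and Zhuang, without any of these tools. Our main inputs are Kawamata--Viehweg vanishing with its standard consequences, the Brian\c{c}on--Skoda theorem and Poisson summation.

\subsection{Strategy of the proof}

After a perturbation, the Reeb vector $\xi$ generates a $\bG_m$-action and $X=\Spec R$ for a graded ring $R=\bigoplus_{m\ge0}R_m$. Let $r=A_{X,\Delta}(\wt_\xi)$. A uniform Izumi inequality gives $\dim R_{\le T}=O((T/r)^n)$ for $T\ge r$. Boundedness thus comes down to showing that $R$ is generated in degree $O(r)$.

Koll\'ar's effective base point freeness bounds the degrees of generators in terms of the least common multiple of the orders of the stabilizers on $X\setminus\{x\}$. This is far too large. For $\bA^n$ with pairwise coprime weights $a_1,\dots,a_n$ it is $\prod a_i$, whereas $r=\sum a_i$. We use instead the cardinality of the \emph{union} $\Lambda$ of the stabilizers, which in this example is at most $r$. The proof then has two independent halves.

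The first half (Proposition \ref{prop:generation}) shows that $R$ is always generated in degree at most $n^{n+2}|\Lambda|$. Indeed, a nonzero Hilbert quasi-polynomial over $R$ cannot vanish at $n|\Lambda|$ consecutive integers, and this is all that the method of \cite{Kol93} requires.

The second half (Proposition \ref{prop:stabilizers}) shows that $|\Lambda|=O(r)$. Restrict functions to a slice transversal to the orbit of a point $p$. If some degrees $m\le T$ are pairwise incongruent modulo the order of the stabilizer of $p$, then the spaces $R_m$ have total dimension only $O((T/r)^{n-1})$. On the other hand, $\dim R_{\le T}$ already has size $(T/r)^n$ when $T$ is a large fixed multiple of $r$. So the order of every stabilizer divides the difference of two degrees occurring in $R_{\le T}$. There are boundedly many such differences, and each is $O(r)$.

The use of $|\Lambda|$ and this pigeonhole argument appear to be new. The volume ratio, and the perturbations of the Reeb vector and of the boundary, come from \cite{Zhu24b}. The uniform Izumi inequality is due to \cite{Zhu24a}, and we include its short proof. Other borrowed ideas are credited where they occur. No result of \cite{Zhu24a,Zhu24b,XZ24} is assumed.

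\subsection{Structure of the article}

Section \ref{s:prelim} contains the definitions and the Izumi inequality. In Section \ref{s:bdd} we state the general boundedness result, Theorem \ref{thm:polarized}. The two halves of its proof occupy Sections \ref{ss:generation} and \ref{ss:stabilizers}, and are combined in Section \ref{ss:proof}. Both directions of Theorem \ref{main:criterion} are deduced in Section \ref{ss:applications}.

\section{Preliminaries} \label{s:prelim}

\subsection{Notation and conventions}

The ground field $\bk$ is algebraically closed of characteristic $0$. For singularities of pairs we follow \cite{KM98}, allowing effective $\bR$-divisors as boundaries. A klt singularity $x\in(X,\Delta)$ is an affine klt pair with a closed point $x$. We write $A_{X,\Delta}(v)$ for the log discrepancy of a divisor or of a real valuation $v$ \cite{JM12,BdFFU15}. The notation $C=C(n,\varepsilon,\dots)$ lists everything on which a positive constant $C$ depends.

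A \emph{Koll\'ar component} over $x\in(X,\Delta)$ is a prime divisor $E=\pi^{-1}(x)$ which is the only exceptional divisor of a proper birational morphism $\pi\colon Y\to X$, such that $(Y,\pi_*^{-1}\Delta+E)$ is plt and $-(K_Y+\pi_*^{-1}\Delta+E)$ is $\pi$-ample. The infimum of $A_{X,\Delta}(E)$ over all such $E$ is $\mldk(x,X,\Delta)$.

\subsection{Log canonical thresholds}

Let $x\in(X,\Delta)$ be a klt singularity of dimension $n$. We write $\lct_x(\cdot)$ for the log canonical threshold at $x$ of a nonzero function or ideal. We put $\Arn_x(f)=1/\lct_x(f)$, which is $0$ if $f(x)\neq0$. For valuations $v$ centered at $x$ with finite log discrepancy, we have
\begin{equation} \label{eq:Arn}
v(f)\le A_{X,\Delta}(v)\cdot\Arn_x(f),
\end{equation}
and similarly for ideals. Also $\Arn_x(fg)\le\Arn_x(f)+\Arn_x(g)$, and $\lct_x(f)\le1$ if $f\in\fm_x$. At a smooth point, \eqref{eq:Arn} gives $\mult_x(f)\le n\cdot\Arn_x(f)$.

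We use the following standard consequence of inversion of adjunction.

\begin{thm}[{\cite[Proposition 1.9]{Amb16}}] \label{thm:lsc}
Let $(\cX,\cD)\to B$ be a flat family of klt pairs over a smooth variety, with $K_{\cX/B}+\cD$ $\bR$-Cartier. Let $\cH$ be an effective Cartier divisor on $\cX$ containing no fiber. Then the function sending $y\in\cX_b$ to $\lct_y(\cX_b,\cD_b;\cH_b)$ is lower semicontinuous on $\cX$ and takes finitely many values.
\end{thm}

The next inequality is well known, cf. \cite{Mus02,Tak06}.

\begin{lem} \label{lem:sum}
Assume that $\Delta$ is a $\bQ$-divisor. For nonzero ideals $\fa,\fb\subseteq\fm_x$ we have $\lct_x(\fa+\fb)\le\lct_x(\fa)+\lct_x(\fb)$. In particular, $\lct_x(\fm_x)\le n$.
\end{lem}

\begin{proof}
Let $\alpha=\lct_x(\fa)$ and $\beta=\lct_x(\fb)$. Take a log resolution of $\Delta$, $\fa$, $\fb$ and $\fa+\fb$. If the inequality fails, then after shrinking $X$ every prime divisor $F$ on the resolution satisfies
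\[
A_{X,\Delta}(F)>(\alpha+\beta)\min\{\ord_F(\fa),\ord_F(\fb)\}.
\]
Consider the divisors with $A_{X,\Delta}(F)\le\alpha\,\ord_F(\fa)+\beta\,\ord_F(\fb)$. Each has either $\ord_F(\fa)>\ord_F(\fb)$ or $\ord_F(\fa)<\ord_F(\fb)$. Divisors of different kinds are disjoint, because $\fa+\fb$ becomes invertible. Both kinds meet the fiber over $x$, as we see from the divisors computing $\alpha$ and $\beta$. But the union of all these divisors is connected near that fiber by the Koll\'ar--Shokurov connectedness theorem \cite[Theorem 5.48]{KM98}, a contradiction. For the last claim, apply the inequality to $n$ generators of a reduction of $\fm_x$.
\end{proof}

\subsection{Local volumes}

Let $v$ be a valuation centered at $x$ with $A_{X,\Delta}(v)<\infty$, and let $\fa_\lambda(v)=\{f\in\cO_{X,x}\mid v(f)\ge\lambda\}$. Following \cite{Li18}, set
\[
\vol(v)=\lim_{\lambda\to\infty}\frac{\ell(\cO_{X,x}/\fa_\lambda(v))}{\lambda^n/n!},\qquad
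\hvol_{X,\Delta}(v)=A_{X,\Delta}(v)^n\cdot\vol(v).
\]
The \emph{local volume} $\hvol(x,X,\Delta)$ is the infimum of $\hvol_{X,\Delta}(v)$ over all such $v$. It is positive \cite[Theorem 1.2]{Li18}.

For any graded sequence $\fb_\bullet$ of $\fm_x$-primary ideals, the sequences $n!\,\ell(\cO_{X,x}/\fb_m)/m^n$ and $\mult(\fb_m)/m^n$ converge to a common limit $\mult(\fb_\bullet)$; see \cite[Theorem 3.8]{LM09} and \cite{Cut13}. Testing with a divisor that computes the threshold of an $\fm_x$-primary ideal $\fb$ gives, as in \cite{Liu18},
\begin{equation} \label{eq:Liu}
\hvol(x,X,\Delta)\le\lct_x(\fb)^n\cdot\mult(\fb).
\end{equation}

The uniform Izumi inequality of \cite[Lemma 3.4]{Zhu24a} is a converse to \eqref{eq:Arn}. We claim no novelty for the proof, which uses sums of graded sequences as in \cite{XZ21}.

\begin{lem} \label{lem:Izumi}
Assume that $\Delta$ is a $\bQ$-divisor. For $v$ as above and $0\ne f\in\cO_{X,x}$,
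\[
\Arn_x(f)\le 4^nn\cdot\frac{\hvol_{X,\Delta}(v)}{\hvol(x,X,\Delta)}\cdot\frac{v(f)}{A_{X,\Delta}(v)}.
\]
\end{lem}

\begin{proof}
We may assume that $f\in\fm_x$ and $A_{X,\Delta}(v)=1$. Put $t=\lct_x(f)$ and $s=t\,v(f)\le1$. Write $\fa_\lambda=\fa_\lambda(v)$. The ideals $\fb_m=\sum_{i=0}^m f^{\lceil ti\rceil}\fa_{m-i}$ form a graded sequence, and
\[
\fb_{2m}\subseteq\fa_m+(f^{\lceil tm\rceil})\subseteq\fb_m.
\]
By the first inclusion and Lemma \ref{lem:sum}, $\lct_x(\fb_{2m})\le 2/m$. Since $(\fa_m:f^j)=\fa_{m-jv(f)}$, the second inclusion gives
\[
\ell(\cO_{X,x}/\fb_m)\le\ell(\cO_{X,x}/\fa_m)-\ell(\cO_{X,x}/\fa_{m-\lceil tm\rceil v(f)}).
\]
Hence $\mult(\fb_\bullet)\le(1-(1-s)^n)\vol(v)\le ns\cdot\vol(v)$. Applying \eqref{eq:Liu} to $\fb_{2m}$ and letting $m\to\infty$, we get $\hvol(x,X,\Delta)\le4^nns\cdot\vol(v)$, which is the claim.
\end{proof}

\subsection{Log Fano cone singularities} \label{ss:cone}

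An effective action of a nontrivial torus $\bT$ on a klt singularity $x\in(X=\Spec R,\Delta)$ is \emph{good} if $x$ is fixed and lies in every orbit closure. A \emph{log Fano cone singularity} is a klt singularity with such an action. Let $R=\bigoplus_\alpha R_\alpha$ be the weight decomposition and $N(\bT)$ the co-weight lattice. A \emph{Reeb vector}, or \emph{polarization}, is a vector $\xi\in N(\bT)_\bR$ which is positive on all nonzero weights of $R$. It defines the valuation
\[
\wt_\xi\Big(\sum f_\alpha\Big)=\min\{\langle\xi,\alpha\rangle\mid f_\alpha\ne0\}.
\]
The \emph{volume ratio} of the polarized cone is
\[
\Theta(X,\Delta;\xi)=\frac{\hvol(x,X,\Delta)}{\hvol_{X,\Delta}(\wt_\xi)}\in(0,1].
\]
It is continuous on the open cone of Reeb vectors \cite[Theorem 2.15(3) and Proposition 2.39]{LX18}. The singularity is \emph{K-semistable} if it has a polarization with $\Theta=1$.

The only log Fano cones of dimension one are $0\in(\bA^1,a\cdot\{0\})$, for which our results are trivial. From now on all cones have dimension $n\ge2$.

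\subsection{Bounded family of singularities}

We use the notion of boundedness from \cite[Definition 2.16]{Zhu24b}.

\begin{defn} \label{defn:bdd}
An \emph{$\bR$-Gorenstein family of klt singularities} $B\subseteq(\cX,\cD)\to B$ is a flat morphism with a section, over a normal base of finite type, such that $K_{\cX/B}+\cD$ is $\bR$-Cartier, $\Supp\cD$ contains no fiber, and each $b\in(\cX_b,\cD_b)$ is a klt singularity.

A set of polarized log Fano cone singularities is \emph{bounded} if there are finitely many such families, each with a fiberwise good action of a torus $\bT_i$, such that every member of the set is isomorphic to a fiber of one of them, polarized by a vector of $N(\bT_i)_\bR$. A set of unpolarized cones is bounded if it underlies a bounded set of polarized ones.
\end{defn}

\subsection{Real coefficients} \label{ss:real}

Let $(X,\Delta=\sum a_i\Delta_i)$ be klt. The vectors $(t_0,t_1,\dots)$ for which $t_0K_X+\sum t_i\Delta_i$ is $\bR$-Cartier form a linear space defined over $\bQ$, whose rational points give $\bQ$-Cartier divisors. Hence $\Delta$ is a convex combination of $\bQ$-divisors $\Delta'$, arbitrarily close to $\Delta$ and with the same support, such that $(X,\Delta')$ is klt. If $\Delta'$ is close enough, then $(X,2\Delta'-\Delta)$ and $(X,2\Delta-\Delta')$ are klt as well, so that
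\begin{equation} \label{eq:perturb}
\tfrac12A_{X,\Delta}\le A_{X,\Delta'}\le2A_{X,\Delta}.
\end{equation}
None of our estimates depends on the denominators of $\Delta'$. Unlike in \cite{Zhu24b}, we therefore do not have to choose $\Delta'$ uniformly.

\section{Boundedness} \label{s:bdd}

The goal of this section is the following result. It is \cite[Theorem 1.4]{XZ24}; with an additional upper bound on $\mldk$, it is \cite[Theorem 3.1]{Zhu24b}.

\begin{thm} \label{thm:polarized}
Fix $n\in\bN$, a finite set $I\subseteq[0,1]$ and $\varepsilon,\theta>0$. The $n$-dimensional polarized log Fano cone singularities $x\in(X,\Delta;\xi)$ with coefficients in $I$ and
\begin{equation} \label{eq:hyp}
\hvol(x,X,\Delta)\ge\varepsilon,\qquad\Theta(X,\Delta;\xi)\ge\theta
\end{equation}
form a bounded set.
\end{thm}

\subsection{Orbifold cones} \label{ss:orbifold}

In Sections \ref{ss:orbifold}--\ref{ss:stabilizers}, we fix an $n$-dimensional polarized log Fano cone $x\in(X=\Spec R,\Delta;\xi)$ such that $\Delta$ is a $\bQ$-divisor and $\xi$ is a primitive vector of $N(\bT)$. Then $\xi$ gives an effective $\bG_m$-action and a grading $R=\bigoplus_{m\ge0}R_m$. Put
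\[
r=A_{X,\Delta}(\wt_\xi),\qquad\fm=\bigoplus_{m>0}R_m,\qquad R_{\le T}=\bigoplus_{m\le T}R_m.
\]
We recall the standard description of $X$ as a cone over $V=\Proj R$.

\begin{enumerate}
\item[(a)] There is an ample $\bQ$-Cartier $\bQ$-divisor $L$ on $V$ with $R_m=H^0(V,\lfloor mL\rfloor)$ for all $m\ge0$ \cite{Dem88}. For $0\ne f\in R_m$, the effective $\bQ$-divisor $D_f=\mathrm{div}_V(f)+mL$ is supported exactly on the zero locus of $f$ in $V$.

\item[(b)] For a prime divisor $P\subseteq V$, let $b_P$ be the denominator of its coefficient in $L$, and let $a_P$ be the coefficient in $\Delta$ of the cone over $P$. Put
\[
\Delta_L=\sum\Big(1-\frac1{b_P}\Big)P,\qquad\Delta_V=\sum\frac{a_P}{b_P}P,\qquad\Gamma=\Delta_L+\Delta_V.
\]
Then $(V,\Gamma)$ is klt, $-(K_V+\Gamma)\sim_\bQ rL$, and $\wt_\xi$ is the order of vanishing along a Koll\'ar component. For homogeneous $f$ and $p\ne x$, the threshold $\lct_p(f)$ equals the threshold of $D_f$ with respect to $(V,\Gamma)$ at the image of $p$. See \cite[Section 4]{Kol04}.

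\item[(c)] Since $X$ has rational singularities \cite[Theorem 5.22]{KM98}, $R$ is Cohen--Macaulay and $H^n_\fm(R)_m=0$ for $m\ge0$ \cite{Fle81}. Moreover, $H^n_\fm(R)_{-m}\cong H^{n-1}(V,\lfloor-mL\rfloor)$ is dual to $H^0(V,K_V+\lceil mL\rceil)$ \cite{Wat81}.
\end{enumerate}

For a closed point $p\ne x$, let $k_p$ be the order of its stabilizer in $\bG_m$. It is the greatest common divisor of the degrees of the homogeneous functions that do not vanish at $p$. In particular, it divides one of the degrees in any given set of homogeneous generators of $\fm$. We define a finite set and an integer by
\[
\Lambda=\{\zeta\in\bC\mid\zeta^{k_p}=1\text{ for some }p\ne x\},\qquad h=n\,|\Lambda|.
\]

\begin{lem} \label{lem:poles}
Let $M$ be a finitely generated, nonnegatively graded $R$-module. Its Hilbert quasi-polynomial has the form
\[
\chi_M(m)=\sum_{\zeta\in\Lambda}Q_\zeta(m)\zeta^m,
\]
where the $Q_\zeta$ are polynomials of degree less than $n$. If $M$ has infinite length, then $\chi_M$ cannot vanish at $h$ consecutive integers.
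\end{lem}

\begin{proof}
By Noether normalization, the Hilbert series $H_M(t)$ is rational with poles of order at most $n$. We show by induction on $\dim M$ that no $\zeta\notin\Lambda$ is a pole. A prime filtration reduces us to $M=R/\fp$ for a homogeneous prime $\fp\ne\fm$. Pick a point $p\ne x$ in the zero set of $\fp$. As $\zeta^{k_p}\ne1$, there is a homogeneous $f$ with $f(p)\ne0$ and $\zeta^{\deg f}\ne1$. Then $(1-t^{\deg f})H_M(t)=H_{M/fM}(t)$, and the induction hypothesis applies.

Since $\Lambda=\Lambda^{-1}$, partial fractions give the formula for $\chi_M$. Thus $\chi_M$ satisfies the linear recurrence of order $h$ with characteristic polynomial $\prod_{\zeta\in\Lambda}(t-\zeta)^n$. If it has $h$ consecutive zeros, it vanishes identically and $M$ has finite length.
\end{proof}

The Grothendieck--Serre formula \cite[Theorem 4.4.3]{BH98} says that $\dim R_m-\chi_R(m)=\sum_i(-1)^i\dim H^i_\fm(R)_m$. By (c), this becomes
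\begin{equation} \label{eq:reciprocity}
\begin{aligned}
\chi_R(m)&=\dim R_m&&(m\ge0),\\
\chi_R(-m)&=(-1)^{n-1}\dim H^0(V,K_V+\lceil mL\rceil)&&(m>0).
\end{aligned}
\end{equation}

\subsection{Effective generation} \label{ss:generation}

The first half of the proof needs no assumption on volumes.

\begin{prop} \label{prop:generation}
With the above notation, the following hold.
\begin{enumerate}
\item The algebra $R$ is generated in degree at most $n^{n+1}h$.
\item We have $r\le h$.
\item If the nonzero coefficients of $\Delta$ are at least $\delta>0$, then some nonzero homogeneous $g\in\fm$ of degree at most $(1+\delta^{-1})h$ vanishes on $\Supp\Delta$.
\end{enumerate}
\end{prop}

We will apply Lemma \ref{lem:poles} to graded multiplier ideals. Let $G\sim_\bQ bL$ be an effective $\bQ$-divisor on $V$, and let $\pi\colon Y\to V$ be a projective log resolution of $\Gamma+G$. Let $J(G)$ be the span of the nonzero homogeneous $f\in R$ such that
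\begin{equation} \label{eq:J}
\ord_F(D_f)+A_{V,\Gamma}(F)>\ord_F(G)
\end{equation}
for every prime divisor $F\subseteq Y$. This is a homogeneous ideal. It is nonzero, as it contains a power of any homogeneous function vanishing on $\Supp G$.

\begin{lem} \label{lem:vanishing}
We have $\dim J(G)_m=\chi_{J(G)}(m)$ for all integers $m\ge b$.
\end{lem}

\begin{proof}
Let $M_m=K_Y+\lceil\pi^*(mL-K_V-\Gamma-G)\rceil$. A rational function $f\neq0$ on $V$ is a section of $M_m$ if and only if $D_f=\mathrm{div}_V(f)+mL$ satisfies \eqref{eq:J} for all $F$. For a prime divisor $P$ on $V$, this inequality gives $\ord_P(D_f)>-1/b_P$, hence $\ord_P(D_f)\ge0$. So such an $f$ lies in $R_m$, and $J(G)_m=H^0(Y,M_m)$.

For $m\ge b$ the divisor $mL-K_V-\Gamma-G\sim_\bQ(m+r-b)L$ is ample. Kawamata--Viehweg vanishing then gives $\dim J(G)_m=\chi(Y,M_m)$. If $qL$ is Cartier, then $M_{m+q}=M_m+\pi^*(qL)$, so $\chi(Y,M_m)$ is a quasi-polynomial in $m$. It must therefore be $\chi_{J(G)}$.
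\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generation}]
For (1) we follow the method of \cite{Kol93}. Let $Z_e\subseteq V$ be the common zero locus of $R_1,\dots,R_e$, with $Z_0=V$. We claim that
\begin{equation} \label{eq:claim}
\text{no irreducible component $Z$ of $Z_e$ is contained in $Z_{ne+h}$.}
\end{equation}
If $Z=V$, this follows from Lemma \ref{lem:poles} and \eqref{eq:reciprocity}. Assume that $Z\ne V$, and let $\fp\subseteq R$ be its homogeneous prime ideal.

We first make $Z$ an lc center. Let $q>ne$ be a multiple of $e!$ such that $qL$ is Cartier. Let $u\in R_q$ be a general linear combination of the powers $f_i^{q/\deg f_i}$, where the $f_i$ form a homogeneous basis of $R_1\oplus\dots\oplus R_e$. Let $c$ be the threshold of $D_u$ with respect to $(V,\Gamma)$ at the generic point of $Z$. For every $p\in X\setminus\{x\}$ lying over $Z$ we have $u\in\fm_p^{q/e}$. By (b) and Lemma \ref{lem:sum}, this gives
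\[
c\le ne/q<1.
\]
By Bertini's theorem, $(V,\Gamma+cD_u)$ is klt outside $Z_e$. As $Z$ is a component of $Z_e$, we can choose a homogeneous $s\in\fm\setminus\fp$ such that on $V\setminus\Supp D_s$ this pair is lc, with $Z$ as its unique lc center.

Fix a log resolution $Y$ of $\Gamma+D_u+D_s$. For rational numbers $0<\tau\ll\sigma\ll1$, set
\[
G=cD_u,\qquad G'=(c-\tau)D_u+\sigma D_s.
\]
We compare the conditions \eqref{eq:J} for $G$ and for $G'$.
\begin{itemize}
\item Suppose that $\ord_F(D_s)>0$; there are finitely many such $F$. Then $\ord_F(G')$ is slightly larger than $\ord_F(G)$. The left side of \eqref{eq:J} lies in the discrete set $\frac1q\bZ+A_{V,\Gamma}(F)$, so the two conditions are equivalent.
\item Suppose that $\ord_F(D_s)=0$. Then the condition for $G'$ always holds. So does the condition for $G$, unless $F$ is an lc place with center $Z$, in which case it says that $f\in\fp$. At least one such lc place lies on $Y$.
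\end{itemize}
It follows that $J(G)=J(G')\cap\fp$, and that $J(G')$ contains a power of $s$. Hence $M=J(G')/J(G)$ is a nonzero ideal of $R/\fp$, and in particular has infinite length. Since $cq\le ne$ and $\sigma$ is small, Lemma \ref{lem:vanishing} gives $\dim M_m=\chi_M(m)$ for $m\ge ne+1$. By Lemma \ref{lem:poles}, $M_m\ne0$ for some $m$ with $ne<m\le ne+h$. Then $R_m\not\subseteq\fp$, which proves \eqref{eq:claim}.

Starting from $e=0$ and applying \eqref{eq:claim} $n$ times, we find that $Z_e=\emptyset$ for $e=n^nh$. Thus $R_1,\dots,R_e$ generate an $\fm$-primary ideal $\fb$, and $R$ is finite over the subalgebra $R'$ that they generate. Let $f\in R_m$ with $m>ne$. It satisfies an equation $f^j+c_1f^{j-1}+\dots+c_j=0$ with $c_i\in R'_{im}\subseteq\fb^{ni}$, so it lies in the integral closure $\overline{\fb^n}$. The Brian\c{c}on--Skoda theorem for $n$-dimensional rational singularities \cite[Theorem 2.1]{LT81} states that $\overline{\fb^n}\subseteq\fb$. Therefore $R_m=\sum_{i=1}^eR_iR_{m-i}$ for all $m>ne$, and (1) follows.

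For the other two parts, Lemma \ref{lem:poles} and \eqref{eq:reciprocity} give an effective divisor $E\sim K_V+\lceil mL\rceil$ for some $1\le m\le h$. As $\lceil mL\rceil\le mL+\Delta_L$, the divisor
\[
G_0=E+(mL+\Delta_L-\lceil mL\rceil)+\Delta_V\sim_\bQ(m-r)L
\]
satisfies $G_0\ge\Delta_V\ge0$. So $r\le m$, which proves (2). By Lemmas \ref{lem:poles} and \ref{lem:vanishing}, the ideal $J(\delta^{-1}G_0)$ contains a nonzero homogeneous $g$ with $\delta^{-1}h<\deg g\le\delta^{-1}h+h$. If $a_P>0$, then \eqref{eq:J} gives
\[
\ord_P(D_g)>\frac{a_P}{\delta b_P}-\frac{1-a_P}{b_P}\ge0.
\]
This proves (3).
\end{proof}

\subsection{Counting stabilizers} \label{ss:stabilizers}

We now bring in the assumptions on volumes.

\begin{prop} \label{prop:stabilizers}
If \eqref{eq:hyp} holds, then there is $C=C(n,\varepsilon,\theta)$ such that:
\begin{enumerate}
\item $\dim R_{\le T}\le C(T/r)^n$ for all $T\ge r$;
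\item $|\Lambda|\le Cr$;
\item every $\bQ$-Cartier Weil divisor on $X$ has Cartier index at most $C$ at $x$.
\end{enumerate}
\end{prop}

The main point is (2). Part (3) is a weak form of \cite[Corollary 1.4]{XZ21}. The intermediate bound \eqref{eq:kp} on a single stabilizer is comparable to \cite[Proposition 3.3]{Han26}. Both of those results rest on the finite degree formula, which the following dimension count lets us avoid. Without the group action, the count is a familiar one, cf. \cite[Theorem 6.7.1]{Kol97}.

\begin{lem} \label{lem:upper}
Let $y\in(S,\Delta_S)$ be a klt singularity of dimension $d\ge1$ with rational coefficients, and let $H$ be a finite group acting on the pair and fixing $y$. Let $W_1,\dots,W_j\subseteq\cO(S)$ be finite-dimensional subspaces on which $H$ acts through pairwise distinct characters. Let $\lambda\ge1$, and suppose that $\Arn_y(f)\le\lambda$ for every nonzero $f$ in any of the $W_i$. Then
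\[
\sum_i\dim W_i\le C(d)\cdot\lambda^d.
\]
\end{lem}

\begin{proof}
Choose a valuation $v$ centered at $y$ with $A_{S,\Delta_S}(v)=1$ and $\hvol_{S,\Delta_S}(v)\le2\,\hvol(y,S,\Delta_S)$. By \eqref{eq:Arn} and Lemma \ref{lem:Izumi}, we have $v\le\Arn_y\le c\,v$ on nonzero functions, where $c=2\cdot4^dd$.

Let $W=\bigoplus W_i$, and let $f=\sum f_i\in W$ have a nonzero component $f_i$. As the characters are distinct, $f_i$ is a linear combination of the translates $\gamma^*f$ with $\gamma\in H$. So $v(\gamma^*f)\le v(f_i)\le\lambda$ for some $\gamma$, and
\[
\Arn_y(f)=\Arn_y(\gamma^*f)\le c\lambda.
\]
By Theorem \ref{thm:lsc}, the set of $(y',[f])\in S\times\bP(W)$ with $\Arn_{y'}(f)>c\lambda$ is closed. Its image in $S$ is closed and misses $y$, so it also misses some smooth point $y'$. Then $\mult_{y'}(f)\le dc\lambda$ for all nonzero $f\in W$. Thus $W$ embeds in the space of $\lfloor dc\lambda\rfloor$-jets at $y'$, whose dimension is at most $(1+dc\lambda)^d$.
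\end{proof}

We also need a lower bound for the Hilbert function that is valid in small degrees. It is an analog of Minkowski's convex body theorem. The proof is modeled on the use of Poisson summation by Siegel \cite{Sie35} and by Cohn and Elkies \cite{CE03}.

\begin{lem} \label{lem:lower}
Let $k=\max_{p\ne x}k_p$. There are constants $\beta=\beta(n)$ and $\kappa=\kappa(n)$ such that
\[
\dim R_{\le T}\ge\kappa\cdot\vol(\wt_\xi)\cdot T^n\qquad\text{for all }T>\beta k.
\]
\end{lem}

\begin{proof}
We write $\widehat\varphi(s)=\int_\bR\varphi(t)e^{-2\pi ist}dt$. There is a continuous function $\varphi\colon\bR\to\bR$, depending only on $n$, such that:
\begin{enumerate}
\item[(i)] $\varphi(t)=O(|t|^{-n-3})$ as $|t|\to\infty$, and $\widehat\varphi$ is supported in an interval $[-\beta,\beta]$;
\item[(ii)] $\int t^j\varphi(t)\,dt=0$ for $0\le j<n-1$, and $\mu:=\int t^{n-1}\varphi(t)\,dt>0$;
\item[(iii)] $\varphi(t)\le0$ for $t>1$, and $(-1)^{n-1}\varphi(t)\le0$ for $t<0$.
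\end{enumerate}
Indeed, $w(t)=(t^{-1}\sin t)^{2n+4}$ has compactly supported Fourier transform. Let $U_0,\dots,U_{n+1}$ be the monic orthogonal polynomials for the weight $w$, with $\deg U_j=j$. Multiplication by a polynomial does not enlarge the support of the Fourier transform, so $\varphi_0=(U_{n-1}-U_{n+1})w$ satisfies (i) and (ii). Choose $a>0$ such that all real roots of $U_{n-1}-U_{n+1}$ lie in $(-a,a)$. Then $\varphi(t)=\varphi_0(a(2t-1))$ satisfies all three conditions.

Write $\chi_R(m)=\sum_{\zeta\in\Lambda}Q_\zeta(m)\zeta^m$. The terms with $\zeta\ne1$ contribute only $O(T^{n-1})$ to $\dim R_{\le T}$ as $T\to\infty$. So the leading term of $Q_1(t)$ is $\vol(\wt_\xi)\,t^{n-1}/(n-1)!$.

Now fix $T>\beta k$. Let $\zeta=e^{2\pi i\alpha}\in\Lambda$ and $\psi(t)=Q_\zeta(t)\varphi(t/T)$. Then $\psi(t)=O(|t|^{-4})$, and $\widehat\psi$ is supported in $(-1/k,1/k)$. Poisson summation gives
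\[
\sum_{m\in\bZ}\psi(m)\zeta^m=\sum_{j\in\bZ}\widehat\psi(j-\alpha).
\]
Since $\alpha$ is rational with denominator at most $k$, each $j-\alpha$ is either zero or of absolute value at least $1/k$. The sum therefore vanishes if $\zeta\ne1$, and equals $\int\psi$ if $\zeta=1$. Adding over $\zeta$ and using (ii), we obtain
\[
\sum_{m\in\bZ}\chi_R(m)\varphi(m/T)=\int Q_1(t)\varphi(t/T)\,dt=\frac{\mu}{(n-1)!}\,\vol(\wt_\xi)\,T^n.
\]
By \eqref{eq:reciprocity} and (iii), the terms on the left with $m\notin[0,T]$ are nonpositive. The remaining terms add up to at most $\max|\varphi|\cdot\dim R_{\le T}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stabilizers}]
By \eqref{eq:hyp} we have $\vol(\wt_\xi)\ge\varepsilon r^{-n}$. Lemma \ref{lem:Izumi}, applied to $\wt_\xi$, gives
\begin{equation} \label{eq:cone Izumi}
\Arn_x(f)\le4^nn\theta^{-1}\cdot T/r\qquad\text{for }0\ne f\in R_{\le T}.
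\end{equation}
Part (1) is now Lemma \ref{lem:upper} for the trivial group.

To prove (2), fix $p\ne x$ and a homogeneous $u\in\fm$ with $u(p)=1$. The action map $\bG_m\times\{u=1\}\to X\setminus\{u=0\}$ is a base change of $t\mapsto t^{\deg u}$, hence is \'etale. So the component $S$ of $\{u=1\}$ through $p$ gives a klt singularity $p\in(S,\Delta|_S)$ of dimension $n-1$. A nonzero $f\in R_m$ pulls back to $t^m\cdot f|_S$ on $\bG_m\times S$. Therefore $f|_S\ne0$ and
\[
\Arn_p(f|_S)=\Arn_p(f)\le\Arn_x(f),
\]
where the inequality holds because $x$ lies in the closure of the orbit of $p$. The stabilizer of $p$ preserves $S$, and acts on $R_m|_S$ through the character $m\bmod k_p$. By \eqref{eq:cone Izumi} and Lemma \ref{lem:upper}, there is $C_1=C_1(n,\theta)$ such that
\begin{equation} \label{eq:slice}
\sum_{m\in\Sigma}\dim R_m\le C_1(T/r)^{n-1}
\end{equation}
whenever $T\ge r$ and $\Sigma\subseteq[0,T]$ is a set of integers that are pairwise incongruent modulo $k_p$.

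We use \eqref{eq:slice} twice. First, cutting $[0,jk_p)$ into $j$ intervals of length $k_p$ gives
\[
\dim R_{\le jk_p-1}\le jC_1(jk_p/r)^{n-1}
\]
for large $j$. Dividing by $j^n$ and letting $j\to\infty$, we get $\varepsilon(k_p/r)^n/n!\le C_1(k_p/r)^{n-1}$. Thus
\begin{equation} \label{eq:kp}
k_p\le n!\,C_1\varepsilon^{-1}r\qquad\text{for all }p\ne x.
\end{equation}
By \eqref{eq:kp} and Lemma \ref{lem:lower}, we can choose $C_2=C_2(n,\varepsilon,\theta)\ge1$ so large that $T=C_2r$ satisfies
\[
\dim R_{\le T}\ge\kappa\varepsilon(T/r)^n>C_1(T/r)^{n-1}.
\]
Now take $\Sigma=\{m\le T\mid R_m\ne0\}$. It is independent of $p$, and by (1) its cardinality is bounded in terms of $n,\varepsilon,\theta$. The inequality \eqref{eq:slice} fails for this set. Hence every $k_p$ divides $m'-m$ for some $m<m'$ in $\Sigma$. Every $\zeta\in\Lambda$ is then a root of one of the polynomials $t^{m'-m}-1$, so that
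\[
|\Lambda|\le|\Sigma|^2\cdot C_2r.
\]
This proves (2).

For (3), let $j$ be the Cartier index at $x$, and let $\tilde x\in\tilde X$ be the associated index one cover \cite[Definition 5.19]{KM98}. It is cyclic of degree $j$ and \'etale in codimension one, and $\tilde x$ is the only point over $x$. With the pulled back boundary it is klt, and $\Arn_{\tilde x}(f)=\Arn_x(f)$ for $0\neq f\in R$ \cite[Proposition 5.20]{KM98}. Choose nonzero eigenfunctions $s_1,\dots,s_j$ on $\tilde X$, one for each character of the Galois group. By \eqref{eq:cone Izumi}, Lemma \ref{lem:upper} applies to the spaces $W_i=s_iR_{\le T}$ for $T\ge r$, and gives
\[
j\cdot\dim R_{\le T}\le C(n)\Big(4^nn\theta^{-1}T/r+\max_i\Arn_{\tilde x}(s_i)\Big)^n.
\]
Letting $T\to\infty$, we obtain $j\varepsilon/n!\le C(n)(4^nn\theta^{-1})^n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:polarized}} \label{ss:proof}

It remains to turn these estimates into families.

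\begin{proof}
Let $x\in(X=\Spec R,\Delta;\xi)$ be as in the theorem, with torus $\bT$. Write $\Delta=\sum a_i\Delta_i$ with distinct prime divisors $\Delta_i$ and $a_i>0$.

\smallskip
\emph{Step 1: a bounded embedding.} Choose a $\bQ$-divisor $\Delta'$ as in Section \ref{ss:real}, with coefficients at least $a_i/2$. Then choose a primitive Reeb vector $\xi'\in N(\bT)$ whose direction is close to that of $\xi$. By \eqref{eq:perturb} and the continuity of $\Theta$, we may assume that $(X,\Delta';\xi')$ satisfies \eqref{eq:hyp} with the constants $2^{-n}\varepsilon$ and $4^{-n-1}\theta$. Grade $R$ by $\xi'$ and let $r=A_{X,\Delta'}(\wt_{\xi'})$.

By Propositions \ref{prop:generation} and \ref{prop:stabilizers}(2), there is $C_3=C_3(n,\varepsilon,\theta,I)\ge1$ such that the space $W=\fm\cap R_{\le C_3r}$ generates $R$ and contains a nonzero function vanishing on $\Supp\Delta$. A basis of $W$ consisting of $\bT$-eigenfunctions gives an embedding $X\subseteq\bA^l$ with $x=0$, and identifies $\bT$ with a subtorus of $\bG_m^l$. Polynomials of degree at most $j$ on $\bA^l$ restrict to elements of $R_{\le jC_3r}$. So Proposition \ref{prop:stabilizers}(1) bounds both $l$ and $\deg X$ by some $d=d(n,\varepsilon,\theta,I)$. Since $\Supp\Delta$ lies in a hyperplane section of $X$, we also have $\sum\deg\Delta_i\le d$.

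\smallskip
\emph{Step 2: finitely many tori.} A subvariety of $\bA^l$ of degree at most $d$ is cut out, as a set, by polynomials of degree at most $d$. For $X$ and the $\Delta_i$, we may take these polynomials to be $\bT$-eigenfunctions. Consider the subgroup of $\bG_m^l$ on which any two monomials of degree at most $d$ with the same $\bT$-weight agree. Its identity component $\bT'$ contains $\bT$, and preserves $X$ and each $\Delta_i$. There are only finitely many possibilities for $\bT'$, since it is determined by a partition of a finite set of monomials. We may therefore fix $l$, $\bT'$ and the list of coefficients $(a_i)$.

\smallskip
\emph{Step 3: the family.} Subvarieties of bounded degree form a bounded family. So there are a scheme $B$ of finite type and closed subschemes $\cX,\cD_i\subseteq\bA^l\times B$ such that each of our tuples $(X,(\Delta_i))$ is the fiber over a point of $B$. Call these points \emph{marked}. By Noetherian induction, we may assume that $B$ is integral and that the marked points are dense, and we may shrink $B$ freely. In particular, a constructible property of the marked fibers may be assumed for all fibers.

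We can thus arrange that $B$ is smooth and affine, and that $\cX$ and the $\cD_i$ are flat over $B$. We can also arrange that each $\cX_b$ is a normal $\bT'$-invariant variety through $0$ lying in no coordinate hyperplane, on which the $\cD_{i,b}$ are distinct $\bT'$-invariant prime divisors. The $\bT'$-action is then fiberwise good, because $\bT'$ contains a one-parameter subgroup with positive weights on all coordinates. Put $\cD=\sum a_i\cD_i$.

Let $(\rho_j)$ be a basis of the abelian group $\bZ+\sum\bZ a_i$. Then $K_{\cX/B}+\cD=\sum\rho_jE_j$, where each $E_j$ is an integral combination of $K_{\cX/B}$ and the $\cD_i$. The $\rho_j$ are linearly independent over $\bQ$, so on a marked fiber each $E_{j,b}$ is $\bQ$-Cartier (Section \ref{ss:real}). By Proposition \ref{prop:stabilizers}(3), there is a single $q>0$ such that $qE_{j,b}$ is Cartier at $0$ for all marked $b$ and all $j$.

After shrinking $B$, the sheaves $\cO_\cX(qE_j)$ have reflexive restrictions to all fibers, and these restrictions are then $\cO_{\cX_b}(qE_{j,b})$. By Nakayama's lemma, $\cO_\cX(qE_j)$ is invertible at the vertex of any marked fiber. After a further shrinking, it is invertible along $\{0\}\times B$. The locus where it is not invertible is closed and $\bT'$-invariant, and hence empty. So $K_{\cX/B}+\cD$ is $\bR$-Cartier.

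Finally, after shrinking once more, a log resolution of $(\cX,\cD)$ restricts to a log resolution of every fiber, with the same discrepancies. The marked fibers are klt, so all fibers are. We have obtained a family as in Definition \ref{defn:bdd}, and the polarization $\xi$ of a marked fiber lies in $N(\bT)_\bR\subseteq N(\bT')_\bR$.
\end{proof}

\subsection{Applications} \label{ss:applications}

We can now prove Theorem \ref{main:criterion}, together with its strengthening \cite[Theorem 1.1]{XZ24}. For the volume bound below we estimate thresholds of functions in $\fm\setminus\fm^2$, a quantity that also appears in \cite[Section 3.2]{Zhu24b}.

\begin{cor} \label{cor:main}
Let $I\subseteq[0,1]$ be finite. For a set $\cS$ of $n$-dimensional K-semistable log Fano cone singularities with coefficients in $I$, the following are equivalent.
\begin{enumerate}
\item $\cS$ is bounded.
\item There are $\varepsilon,A>0$ such that $\hvol\ge\varepsilon$ and $\mldk\le A$ on $\cS$.
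\item There is $\varepsilon>0$ such that $\hvol\ge\varepsilon$ on $\cS$.
\end{enumerate}
\end{cor}

\begin{proof}
Clearly (2) implies (3), and (3) implies (1) by Theorem \ref{thm:polarized} with $\theta=1$.

Assume (1). It is enough to treat one family $B\subseteq(\cX,\cD)\to B$ with a fiberwise good $\bT$-action. By Noetherian induction, we may assume that $B$ is a smooth variety and shrink it freely. By Sumihiro's theorem, any point of the section has a $\bT$-invariant affine neighborhood. Such a neighborhood contains every fiber whose vertex it contains. So we may assume that $B$ and $\cX$ are affine.

Choose nonzero eigenfunctions $z_1,\dots,z_l$ generating $\cO(\cX)$ over $\cO(B)$, and shrink $B$ so that none of them vanishes identically on a fiber. A primitive integral Reeb vector $\eta$ of one fiber is then a Reeb vector of all fibers. Let $e\ge1$ bound the $\eta$-degrees of the $z_i$. Let $x\in(X=\Spec R,\Delta)$ be a fiber, graded by $\eta$.

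Each $k_p$ divides the degree of some $z_i$ of positive degree, so $|\Lambda|\le le$. By (b) and Proposition \ref{prop:generation}(2), the valuation $\wt_\eta$ is given by a Koll\'ar component with log discrepancy at most $nle$. Both assertions are preserved under convex combinations of boundaries, so they hold for real coefficients too. Thus $\mldk(x,X,\Delta)\le nle$.

For the volume, consider the pairs $(b,F)$, where $b\in B$ and $F$ is a polynomial of degree at most $e$ in the $z_i$ with $F|_{\cX_b}\ne0$. They are parametrized by an open subset of a vector bundle over $B$. So by Theorem \ref{thm:lsc}, there is $c>0$, independent of the fiber, such that $\lct_x(f)\ge c$ for all nonzero $f\in R_{\le e}$. If $f\in\fm\setminus\fm^2$, then its lowest degree term lies in $R_{\le e}$, because $R_m\subseteq\fm^2$ for $m>e$. The $\bG_m$-action degenerates $f$ to this term, so Theorem \ref{thm:lsc} gives
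\[
\lct_x(f)\ge c\qquad\text{for all }f\in\fm\setminus\fm^2.
\]

Now suppose that the fiber has a K-semistable polarization $\xi$, possibly for another torus. Scale it so that $A_{X,\Delta}(\wt_\xi)=1$. Choose eigenfunctions for that torus which lift a basis of $\fm/\fm^2$. They generate $R$, so $n$ of them, say $f_1,\dots,f_n$, are algebraically independent. By \eqref{eq:Arn}, $\wt_\xi(f_i)\le1/c$. The monomials of degree less than $c\lambda$ in the $f_i$ are thus linearly independent eigenfunctions of $\xi$-weight less than $\lambda$. They stay independent modulo $\fa_\lambda(\wt_\xi)$, and therefore
\[
\hvol(x,X,\Delta)=\vol(\wt_\xi)\ge c^n.
\]
This proves (2).
\end{proof}

\end{document}
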